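\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}%
  \z@{.35\linespacing\@plus.15\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
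\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}

\title[Rapid mixing across the Widom--Rowlinson phase transition]
{Rapid Mixing Across the\\ Widom--Rowlinson Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Must a phase transition defeat a local sampling algorithm? For the hard-core
model on bipartite graphs it does: in the worst case, Glauber dynamics is
exponentially slow at any fixed distance above the uniqueness threshold.
We show that the continuum version of this model, the Widom--Rowlinson gas,
behaves differently.

Consider a box in $\R^d$ with the two species as boundary conditions on two
opposite faces. We prove that its Glauber dynamics mixes in time $O(m^6)$,
where $m$ is the total activity in the box. The constant is absolute, and the
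bound holds \emph{at all activities and in every dimension}. In particular, it
holds at the critical point and throughout phase coexistence. This gives a
fully polynomial randomized approximation scheme for the partition function.
In each fixed dimension, it also gives an additive-$\eps$ approximation of the
infinite-volume pressure in time $\poly(1/\eps)$ on the entire phase diagram.

The proof uses no correlation decay and no information about the phases.
We translate a configuration by passing an empty slab through it, one particle
at a time. This connects a measure below equilibrium to a measure above it,
and monotonicity forces both to relax. The same argument shows that spatial
coupling makes the hard-core Glauber dynamics of any bipartite graph rapidly
mixing at any prescribed multiple of the uniqueness threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

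When does a physical phase transition become a computational one?
The question is best understood for the hard-core model, which gives each
independent set $I$ of an $n$-vertex graph a probability proportional to
$\lambda^{|I|}$. On graphs of maximum degree $\Delta$, approximate counting is
tractable below the tree-uniqueness threshold
$\lambda_{\mathrm c}(\Delta)\sim e/\Delta$~\cite{Wei06}, and NP-hard above
it~\cite{Sly10,SS14}. Ju, Liu, and Yin~\cite{JLY26} recently described the
crossover. For fixed $\Delta$ and small $\delta\ge0$, the worst-case mixing
time of Glauber dynamics at $\lambda=(1+\delta)\lambda_{\mathrm c}(\Delta)$ is
$\exp\{\Theta(n\delta^2/\Delta)\}$, up to polynomial factors. They ask how to
tell the slowdown of a particular algorithm apart from a barrier that belongs
to the problem.

This question is most pressing for bipartite systems. The slow-mixing
examples of~\cite{MWW09,JLY26} are bipartite, but no NP-hardness is known for
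the bipartite counting problem $\#\mathrm{BIS}$~\cite{DGGJ04}. Even in
Euclidean geometry, the general methods work from the two ends of the phase
diagram. Correlation decay handles low activity, and contour expansions handle
high activity. Neither reaches a critical point, and polynomial bounds at
critical points have relied on special properties of the model, as in the
Ising case.

We study the bipartite hard-core model in continuous space, introduced by
Widom and Rowlinson~\cite{WR70}. It has two species of particles, $\sA$ and
$\sB$, with activities $z_\sA,z_\sB>0$. Particles of the same species do not
interact. A pair of particles of different species at distance $\rho$
contributes a weight $w(\rho)$, where
\begin{equation}\label{eq:w}
 w:[0,\infty)\to[0,1]\text{ is nondecreasing},\qquad
 w(\rho)=1\text{ for }\rho\ge1.
\end{equation}
The original model has the hard constraint $w=\mathbf 1_{[1,\infty)}$.
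In every dimension $d\ge2$, it has a unique Gibbs measure at small activities,
whereas an $\sA$-rich and a $\sB$-rich phase coexist when $z_\sA=z_\sB$ is
large~\cite{Rue71,CCK95}. Soft repulsions give phase transitions as
well~\cite{LL72}. These are among the few continuum particle systems for which
a phase transition has been proved.

We show that this transition does not obstruct efficient computation.
Under the boundary conditions used to create an interface, the simplest local
dynamics mixes in polynomial time on the whole phase diagram.

\subsection{Main results}

Fix $d\ge1$ and a weight $w$ satisfying \eqref{eq:w}. Let
$\cR=\Sigma\times[0,L]$, where $\Sigma\subset\R^{d-1}$ is a box and $L\ge2$.
\emph{Opposite boundary conditions} confine the two species to
\[
 \cR_\sA=\Sigma\times[0,L-1],\qquad \cR_\sB=\Sigma\times[1,L].
\]
For the hard constraint, this is the effect of covering the bottom face with
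$\sA$ particles and the top face with $\sB$ particles. The other faces are
free. The partition function is
\[
 Z=\sum_{i,j\ge0}\frac{z_\sA^i z_\sB^j}{i!\,j!}
   \int_{\cR_\sA^i}\int_{\cR_\sB^j}
   \prod_{p\le i,\,q\le j}w(|a_p-b_q|)\dd b\dd a,
\]
and $\mu$ denotes the corresponding Gibbs measure. The size of an instance is
measured by
\[
 m=\lceil(z_\sA+z_\sB)\operatorname{vol}(\cR)\rceil,
\]
which bounds the expected number of particles.

\begin{problem}[Approximate sampling]\label{prob:sample}
Given $\cR,z_\sA,z_\sB$ and $\eps\in(0,1/4)$, output a configuration whose law
is within total variation distance $\eps$ of $\mu$.
\end{problem}

\begin{problem}[Approximate counting]\label{prob:count}
Given the same input, output a number that lies in
$[(1-\eps)Z,(1+\eps)Z]$ with probability at least $3/4$.
\end{problem}

\paragraph{Glauber dynamics at all activities.}
In the continuum, Glauber dynamics is the following birth-and-death
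process~\cite{Pre75}. Each particle dies at rate one. New particles of each
species are proposed in its region, at a rate per unit volume equal to its
activity. A proposal is accepted with probability equal to the product of its
weights with the current particles of the other species. Write
$P_t(\eta,\cdot)$ for the law at time $t$ from an initial configuration $\eta$
with $|\eta|$ particles.

\begin{theorem}[Rapid mixing at all activities]\label{thm:mixing}
For every $d$, $w$, $\cR$ and all $z_\sA,z_\sB>0$, Glauber dynamics with
opposite boundary conditions has spectral gap at least $1/(3400\,m^6)$.
Moreover, for every initial configuration $\eta$ and every $t\ge0$,
\[
 \TV\bigl(P_t(\eta,\cdot),\mu\bigr)
 \le(2+|\eta|)\exp\Bigl\{-\frac{t}{3400\,m^6}\Bigr\}.
\]
\end{theorem}

Thus critical slowing down is at most polynomial in every dimension.
The theorem assumes nothing about the location or order of the transition.

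\paragraph{Sampling and counting.}
An \emph{update} is one proposal or one death; its cost is discussed in
Section~\ref{sec:conventions}.

\begin{theorem}[Algorithms at all activities]\label{thm:algorithms}
Problem~\ref{prob:sample} can be solved with $O(m^7\log(1/\eps))$ updates in
expectation. Problem~\ref{prob:count} can be solved with
$O(m^9\eps^{-2}\log(m/\eps))$ updates in expectation. The constants are
absolute.
\end{theorem}

The boundary conditions disappear from the consequences in infinite volume.
Let $Z_L^{\mathrm{free}}$ be the partition function when both species may
occupy all of $[0,L]^d$. The \emph{pressure} is
$p(z_\sA,z_\sB)=\lim_{L\to\infty}L^{-d}\log Z_L^{\mathrm{free}}$
\cite{Rue69}.

\begin{corollary}[Computation in infinite volume]\label{cor:infinite}
Fix $d$. There are randomized algorithms that, for all $z_\sA,z_\sB>0$,
$\eps\in(0,1/4)$, and $\ell\ge1$, perform the following tasks in expected time
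polynomial in $z_\sA+z_\sB$, $1/\eps$, and $\ell$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Approximate $p(z_\sA,z_\sB)$ within additive error $\eps$, with
probability at least $3/4$.
\item Given $\theta\in[0,\eps]$, output a configuration in $[0,\ell]^d$.
For all but an $\eps$ fraction of these $\theta$, its law is within total
variation distance $\eps$ of the restriction of every translation-invariant
Gibbs measure on $\R^d$ with activities $(z_\sA e^\theta,z_\sB e^{-\theta})$.
\end{enumerate}
\end{corollary}

\paragraph{Spatially coupled bipartite graphs.}
The mechanism also has a discrete form. Let $H=(U,V,E)$ be any bipartite graph
with $b$ vertices and nonempty sides. For integers $r\ge0$ and $N\ge2r+1$, the
\emph{coupled graph} $H^{r,N}$ has vertices
\[
 (u,i)\quad(u\in U,\ 1\le i\le N-r),\qquad
 (v,j)\quad(v\in V,\ r<j\le N).
\]
It joins $(u,i)$ to $(v,j)$ whenever $uv\in E$ and $|i-j|\le r$.

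\begin{theorem}[One layer determines the exponent]\label{thm:graphs}
Let $n=b(N-r)$ and $\Lambda=b\log(1+\lambda)$. For every $\lambda>0$,
single-site Glauber dynamics for the hard-core model on $H^{r,N}$ satisfies
\[
 t_{\mathrm{rel}}\le Cn^7e^{3\Lambda},\qquad
 t_{\mathrm{mix}}(1/4)\le Cn^8e^{3\Lambda}\log(2+\lambda+\lambda^{-1}),
\]
where $C$ is absolute. There are instances with arbitrarily large $\Lambda$
and $t_{\mathrm{rel}}\ge e^{\Lambda/2}$.
\end{theorem}

The exponent does not depend on $r$, although each edge may span $r$ layers.
Suppose $H$ is $\Delta_0$-regular and $N>3r$. Then $H^{r,N}$ has maximum
degree $\Delta=(2r+1)\Delta_0$. For any $K\ge1$, its Glauber dynamics mixes
rapidly at $\lambda=K\lambda_{\mathrm c}(\Delta)$ as soon as $r\ge Kb$.

\begin{remark}[Scope]\label{rem:scope}
The boundary conditions cannot simply be dropped. If both sides of a single
edge occupy layers $1,\ldots,N$ and $r=N$, the resulting graph is $K_{N,N}$.
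At $\lambda=1$ it has $\Lambda=2\log2$ and relaxation time at least $2^N$;
see Section~\ref{sec:graphs}. Our results do not give a polynomial-time
algorithm for general $\#\mathrm{BIS}$, which is the case $r=0$.
Nor do they cover the nearest-neighbor model on $\Z^d$, where the thinnest
available layer has total fugacity of order $L^{d-1}$.
\end{remark}

\subsection{Related work}

\paragraph{Continuum particle systems.}
H\"aggstr\"om, van Lieshout, and M\o ller~\cite{HLM99} and Kendall and
M\o ller~\cite{KM00} used monotonicity for exact simulation of the
Widom--Rowlinson model and related point processes. We use the same partial
order, together with the dominating process of~\cite{KM00}.
For continuum gases, spectral gaps and polynomial-time algorithms are known at
low activity~\cite{BCC02,MP22}; this includes approximate counting for the
Widom--Rowlinson model~\cite{FGKKP22}. We know of no earlier polynomial bound,
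for any algorithm, that covers the critical point of this model.

\paragraph{Algorithms at all temperatures.}
Jerrum and Sinclair~\cite{JS93} approximate the ferromagnetic Ising partition
function at all temperatures through its expansion in subgraphs.
Polynomial mixing of the critical Ising Glauber dynamics is known on
$\Z^2$~\cite{LS12} and on $\Z^d$ for $d\ge5$~\cite{BD24}; both proofs use
information about critical correlations. The Potts model on $\Z^d$ has
algorithms at all temperatures when the number of colors is large enough for
contour methods to cover its transition~\cite{BCHPT20}. The hard-core model
has algorithms at all fugacities on suitable bipartite
expanders~\cite{NP26}. For arbitrary bipartite graphs, Liu and Yin~\cite{LY26}
obtain running time $\exp\{\widetilde O(n^{1/3})\}$.

\paragraph{Censoring and comparison.}
Bounding a monotone chain by one whose boundary is released gradually is the
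censoring method of Peres and Winkler~\cite{PW13}, used for the
low-temperature Ising model by Martinelli and Toninelli~\cite{MT10}.
Galanis and \v{S}tefankovi\v{c}~\cite{GS26} make a related comparison with an
annealed external field. Our second step is of this kind. Its input is
supplied by a path comparison in the sense of Diaconis and
Saloff-Coste~\cite{DS93}. We need paths between only two measures, which are
translates of each other, and we need no estimate on equilibrium
correlations.

\paragraph{Spatial coupling and sliding.}
In coding theory, a favorable boundary can drive a wave through a chain of
coupled copies and thereby remove a metastable state~\cite{KRU11}.
The same effect occurs for chains of mean-field ferromagnets~\cite{HMU12}.
Those analyses concern deterministic recursions, and
Theorem~\ref{thm:graphs} is a counterpart for the stochastic dynamics over an
arbitrary bipartite base graph. Comparing a monotone system with its own
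translates is also the idea of the sliding method for elliptic
equations~\cite{BN91}.

\section{Proof outline}\label{sec:outline}

Both mixing theorems follow from one statement about gases built from
identical layers. We give that statement here, along with the three lemmas
behind it. Their proofs appear in later sections.

\subsection{Layered gases}

Let $Y=Y_\sA\sqcup Y_\sB$ be a standard Borel space with a finite measure
$\mathrm dy$. A particle is a point $x=(y,s)\in Y\times\R$. Its species is
determined by $y$, and its \emph{height} is $s(x)=s$. Put
$\mathrm dx=\mathrm dy\dd s$ and $T(y,s)=(y,s+1)$. A configuration is a set of
particles, finitely many in each bounded range of heights. We write $\eta+x$
and $\eta-x$ for insertion and deletion. All functions are measurable.

Let $w(x,x')\in[0,1]$ be symmetric and equal to one on pairs of the same
species. For an activity function $z\ge0$, let $\Pi_z$ be the Poisson law with
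intensity $z(x)\dd x$, and let $\E_z$ be its expectation. Define
\[
 W(\eta)=\prod_{\{x,x'\}\subseteq\eta}w(x,x'),\qquad
 Q(z)=\E_zW,\qquad
 \mu_z(\mathrm d\eta)=\frac{W(\eta)}{Q(z)}\,\Pi_z(\mathrm d\eta).
\]

\begin{definition}[Layered gas]\label{def:layered}
Let $N\ge1$ be an integer and put $\cR=Y\times[0,N]$. The pair $(w,z)$ is a
\emph{layered gas} with $N$ layers if the following hold.
\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item\label{L1} \emph{Stretching.} We have $w(Tx,Tx')=w(x,x')$ for all
$x,x'$, and $w(x,Tx')\ge w(x,x')$ whenever $s(x)<s(x')$.
\item\label{L2} \emph{Monotone activities.} We have $z(Tx)\le z(x)$ for
species $\sA$, and $z(Tx)\ge z(x)$ for species $\sB$.
\item\label{L3} \emph{Pure ends.} The activity vanishes for species $\sA$
above height $N$ and for species $\sB$ below height $0$. Also, $w(x,x')=1$
whenever $x\notin\cR$ and $z(x)z(x')>0$.
\end{enumerate}
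Its \emph{layer activity}, assumed finite, is
$\Lambda=\Lambda_\sA+\Lambda_\sB$, where
\[
 \Lambda_\sA=\lim_{j\to-\infty}\int_{Y_\sA\times[j,j+1]}z\dd x,\qquad
 \Lambda_\sB=\lim_{j\to\infty}\int_{Y_\sB\times[j,j+1]}z\dd x.
\]
The limits are over integers and exist by \ref{L2}.
\end{definition}

Fix $m\ge\max\{1,\int_\cR z\dd x\}$. For every $z'\le z$, condition \ref{L3}
shows that $Q(z')\ge e^{-m}$ and that the particles outside $\cR$ do not
interact. They are included only so that whole configurations can be
translated. The dynamics, the particle count $|\eta|$, and all test functions
refer to $\eta\cap\cR$.

In the Glauber dynamics, particles die at rate one, and a particle is born at
$x\in\cR$ with rate density $z(x)\prod_{x'\in\eta}w(x,x')$. This defines a
semigroup $P_t$ on all finite configurations in $\cR$. It is reversible for
$\mu=\mu_z$, with Dirichlet form
\[
 \cE(g)=\E_\mu\sum_{x\in\eta\cap\cR}\bigl(g(\eta)-g(\eta-x)\bigr)^2.
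\]

\begin{theorem}[Mixing of layered gases]\label{thm:layered}
The Glauber dynamics of a layered gas has spectral gap at least
\[
 \gamma=\frac{e^{-2\Lambda}}{448\,N^3m^3}.
\]
For all $\eta$ and $t\ge0$, we also have
$\TV(P_t(\eta,\cdot),\mu)\le(2+|\eta|)e^{-\gamma t}$.
\end{theorem}

In the continuum we may choose the layers as thin as we like, and this removes
the exponential factor.

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Take $N=m$ and measure the last coordinate $x_d$ in units of $L/N$. Let
$Y_\sA,Y_\sB$ be copies of $\Sigma$, each with $L/N$ times Lebesgue measure.
On the infinite cylinder, give species $\sA$ activity $z_\sA$ where
$x_d\le L-1$, give species $\sB$ activity $z_\sB$ where $x_d\ge1$, and set the
remaining activities to zero.

Raising the higher of two particles increases their distance, so \eqref{eq:w}
gives \ref{L1}. Condition \ref{L2} is immediate. An $\sA$ particle with
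$x_d<0$ is at distance more than one from every admissible $\sB$ particle, and
similarly at the top, so \ref{L3} holds. Finally,
$\Lambda=(z_\sA+z_\sB)\operatorname{vol}(\cR)/N\le1$.
Apply Theorem~\ref{thm:layered} and use $448e^2<3400$.
\end{proof}

\subsection{Passing a gap through the gas}

Starting from $z$, withdraw one species by one layer:
\begin{equation}\label{eq:zpm}
 z^+=\begin{cases}z&\text{for species }\sA,\\
                  z\circ T^{-1}&\text{for species }\sB,\end{cases}
 \qquad
 z^-=\begin{cases}z\circ T&\text{for species }\sA,\\
                  z&\text{for species }\sB.\end{cases}
\end{equation}
By \ref{L2}, both functions are at most $z$. Write $\mu^\pm=\mu_{z^\pm}$.
The measure $\mu^+$ favors $\sA$ and the measure $\mu^-$ favors $\sB$.
Nevertheless they are translates, since $z^+=z^-\circ T^{-1}$.

To translate a configuration, raise its particles one at a time, starting with
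the highest. At every stage, an empty slab of width one separates the raised
particles from the others. Such a slab costs a factor of at most $e^\Lambda$
in probability, wherever it lies. Each move consists of one death and one
birth, which gives the following bound. A function has \emph{linear growth} if
$|g(\eta)|\le C(1+|\eta|)$ for some $C$. We write $\nu g=\E_\nu g$.

\begin{lemma}[Gap flow]\label{lem:flow}
For every layered gas and every function $g$ of linear growth,
\[
 |\mu^+g-\mu^-g|\le2e^\Lambda\sqrt{m\,\cE(g)}.
\]
\end{lemma}

\subsection{From one layer to the whole box}

Write $\eta\preceq\eta'$ if $\eta'$ contains every $\sA$ particle of $\eta$
and $\eta$ contains every $\sB$ particle of $\eta'$. The dynamics preserves
this order, and $\mu$ lies between $\mu^-$ and $\mu^+$.
Lemma~\ref{lem:flow} shows that the chains started from $\mu^-$ and $\mu^+$
approach each other. Since equilibrium stays between them, they approach
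equilibrium.

\begin{lemma}[Relaxation of one layer]\label{lem:layer}
For every layered gas, every increasing $g$ of linear growth, and every
$\tau>0$,
\[
 \mu^+P_\tau g\le\mu g+2e^\Lambda\sqrt{\frac{m\Var_\mu g}{2e\tau}}.
\]
\end{lemma}

Withdrawing species $\sB$ by $N$ layers removes it from $\cR$. We restore it
one layer at a time, and the errors in Lemma~\ref{lem:layer} add up.
Let $\pi_\sA$ and $\pi_\sB$ be the Poisson laws in $\cR$ of one species alone,
with intensity $z$. Let $M(\eta)$ be the number of $\sA$ particles minus the
number of $\sB$ particles in $\cR$.

\begin{lemma}[Relaxation from the pure states]\label{lem:pure}
For every layered gas, at time $t_*=64N^3m^3e^{2\Lambda}$,
\[
 \pi_\sA P_{t_*}M\le\mu M+\tfrac14,\qquad
 \pi_\sB P_{t_*}M\ge\mu M-\tfrac14.
\]
\end{lemma}

If $\eta\preceq\eta'$, then $M(\eta')-M(\eta)$ is the number of particles on
which they differ. The two pure states therefore coalesce by time $t_*$ with
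probability at least $1/2$. Every other start is trapped between them once its
initial particles have died, and Theorem~\ref{thm:layered} follows.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:flow}
proves Lemma~\ref{lem:flow}, and Section~\ref{sec:mixing} proves the other two
lemmas and Theorem~\ref{thm:layered}. Section~\ref{sec:counting} gives the
algorithms, and Section~\ref{sec:graphs} treats coupled graphs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Poisson processes}

We use the mapping and superposition theorems, and the Mecke
equation~\cite[Theorem~4.1]{LP18}: for every $F\ge0$,
\begin{equation}\label{eq:mecke}
 \E_z\sum_{x\in\eta}F(x,\eta-x)=\int z(x)\,\E_zF(x,\eta)\dd x.
\end{equation}
If $\int z<\infty$, the partition function is $Z(z)=e^{\int z}Q(z)$.

\begin{lemma}[Removing activity]\label{lem:remove}
Suppose $z'\le z$ and $a=\int(z-z')\dd x<\infty$. Then
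$\E_{z'}F\le e^a\E_zF$ for every $F\ge0$, and $Q(z)\le Q(z')$.
If $\int z<\infty$, then $e^{-a}Z(z)\le Z(z')\le Z(z)$.
\end{lemma}

\begin{proof}
A sample from $\Pi_z$ is the union of independent samples from $\Pi_{z'}$ and
$\Pi_{z-z'}$. The second sample is empty with probability $e^{-a}$, which
proves the first claim. Adding particles cannot increase $W$, which proves the
second. Together they give $Q(z)\le Q(z')\le e^aQ(z)$, and hence the last
claim.
\end{proof}

\subsection{Glauber dynamics and the monotone coupling}\label{sec:coupling}

This subsection uses only $\int_\cR z\le m$, not
Definition~\ref{def:layered}. Reversibility and the formula for $\cE$ follow
from \eqref{eq:mecke}. The total jump rate from $\eta$ is at most $m+|\eta|$,
and $|\eta|$ has finite moments of all orders under $\mu$. Thus functions of
linear growth belong to the domain of the generator in $L^2(\mu)$.
Since $ae^{-2a\tau}\le1/(2e\tau)$ for $a\ge0$, the spectral theorem gives
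\begin{equation}\label{eq:smoothing}
 \cE(P_\tau g)\le\frac{\Var_\mu g}{2e\tau}.
\end{equation}

We construct the dynamics for all activities $z'\le z$ together.
\emph{Proposals} arrive in $\cR$ with intensity $z(x)\dd x\dd t$. Each carries
an exponential lifetime of mean one and a uniform mark $u\in[0,1]$.
The chain with activity $z'$ and current state $\eta$ accepts a proposal at
$x$ if
\begin{equation}\label{eq:accept}
 u<\frac{z'(x)}{z(x)}\prod_{x'\in\eta}w(x,x').
\end{equation}
It keeps the particle until the lifetime expires. Initial particles also have
independent exponential lifetimes, and a particle common to several chains has
the same lifetime in all of them. The expected number of particles at time $t$
is at most
\begin{equation}\label{eq:count}
 e^{-t}|\eta|+m,
\end{equation}
where $\eta$ is the initial state. This remains true if $z'$ is changed during
the run. In particular, $P_t$ preserves linear growth.

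Write $z'\preceq z''$ if $z'\le z''$ for species $\sA$ and $z'\ge z''$ for
species $\sB$.

\begin{lemma}[Monotone coupling, cf.~\cite{Pre75,KM00}]\label{lem:monotone}
Let $z',z''\le z$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $z'\preceq z''$ and $\eta'\preceq\eta''$, the chains with these
activities and initial states remain ordered at all times.
\item There is a coupling of $\Xi\sim\Pi_z$ with configurations
$\eta^{z'}\sim\mu_{z'}$ in $\cR$, for all $z'\le z$, such that
$\eta^{z'}\subseteq\Xi$ always, and $\eta^{z'}\preceq\eta^{z''}$ whenever
$z'\preceq z''$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an $\sA$ proposal, the threshold in \eqref{eq:accept} is at least as large
in the higher chain, which has fewer $\sB$ particles. For a $\sB$ proposal the
reverse holds. Deaths are simultaneous, so (i) follows.

For (ii), generate proposals at all real times, and let $\Xi$ consist of those
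alive at time zero. The number of living proposals is a stationary
$M/M/\infty$ queue, so it is almost surely zero at some negative time. Start
every chain from the empty set at such a time, and let $\eta^{z'}$ be its
state at time zero. This state does not depend on which such time is used.
A chain started from $\mu_{z'}$ at time $-t$ agrees with $\eta^{z'}$ at time
zero with probability tending to one as $t\to\infty$. Hence
$\eta^{z'}\sim\mu_{z'}$, and (i) gives the ordering.
\end{proof}

Part (ii) and $m\ge1$ imply, for every $z'\le z$,
\begin{equation}\label{eq:moments}
 \E_{\mu_{z'}}|\eta|\le m,\qquad
 \E_{\mu_{z'}}(|\eta|+m)^2\le m+4m^2\le5m^2.
\end{equation}

\subsection{Computational conventions}\label{sec:conventions}

The algorithms use real arithmetic, logarithms, exponentials, uniform random
numbers, and evaluations of $w$, each at unit cost. A proposal is tested
against the current particles. From the empty start, an update therefore costs
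$O(dm)$ operations on average, by \eqref{eq:count}.

On a graph, one step of Glauber dynamics resamples a uniformly chosen vertex.
Its relaxation time $t_{\mathrm{rel}}$ is the inverse of the spectral gap, and
$t_{\mathrm{mix}}(1/4)\le\lceil t_{\mathrm{rel}}\log(4/\mu_{\min})\rceil$,
where $\mu_{\min}$ is the smallest stationary
probability~\cite[Chapter~12]{LP17}.

\section{The gap flow}\label{sec:flow}

For $t\in\R$, let $S_t\eta$ be obtained from $\eta$ by applying $T$ to every
particle of height greater than $t$. We first bound the cost of the resulting
empty slab.

\begin{lemma}[Cost of a gap]\label{lem:gapcost}
For every $t\in\R$ and every $F\ge0$,
$\E_{z^-}F(S_t\eta)\le e^\Lambda\,\E_zF(\eta)$.
\end{lemma}

\begin{proof}
If $\eta\sim\Pi_{z^-}$, then $S_t\eta$ is a Poisson process. Since
$z^-\circ T^{-1}=z^+$, its intensity is
\[
 z^{(t)}(x)=\begin{cases}
 z^-(x),&s(x)\le t,\\ 0,&t<s(x)\le t+1,\\ z^+(x),&s(x)>t+1.
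 \end{cases}
\]
In particular, $z^{(t)}\le z$. For species $\sA$, the two intensities agree
above height $t+1$. For every integer $j<t$, their difference between heights
$j$ and $t+1$ has integral
\[
 \int_{Y_\sA\times[j,t+1]}z\dd x-\int_{Y_\sA\times[j,t]}z\circ T\dd x
 =\int_{Y_\sA\times[j,j+1]}z\dd x.
\]
This tends to $\Lambda_\sA$ as $j\to-\infty$. For species $\sB$, the
intensities agree below height $t$. For every integer $j>t$, their difference
between heights $t$ and $j+1$ has integral
\[
 \int_{Y_\sB\times[t,j+1]}z\dd x-\int_{Y_\sB\times[t+1,j+1]}z\circ T^{-1}\dd x
 =\int_{Y_\sB\times[j,j+1]}z\dd x.
\]
This tends to $\Lambda_\sB$ as $j\to\infty$. Thus
$\int(z-z^{(t)})\dd x=\Lambda$, and Lemma~\ref{lem:remove} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
The map $T$ sends $\Pi_{z^-}$ to $\Pi_{z^+}$ and preserves $W$. Hence
\begin{equation}\label{eq:translate}
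 \mu^+g-\mu^-g
 =\frac1{Q(z^-)}\,\E_{z^-}\bigl[W(\eta)\bigl(g(T\eta)-g(\eta)\bigr)\bigr].
\end{equation}
Put $D_xg(\xi)=g(\xi+x)-g(\xi)$. This is zero when $x\notin\cR$.

\paragraph{The path.}
Almost surely, the particles of $\eta$ have distinct heights. Start from
$S_N\eta$, which agrees with $\eta$ in $\cR$. Raise the finitely many
particles with heights in $[-1,N]$, in decreasing order of height.
The final configuration agrees with $T\eta$ in $\cR$. The move of a particle
$x$ goes from $S_{s(x)}(\eta-x)+x$ to $S_{s(x)}(\eta-x)+Tx$. Splitting each
move into a deletion and an insertion gives
\[
 |g(T\eta)-g(\eta)|
 \le\sum_{x\in\eta}\Bigl(\bigl|D_xg(S_{s(x)}(\eta-x))\bigr|
                        +\bigl|D_{Tx}g(S_{s(x)}(\eta-x))\bigr|\Bigr).
\]
By \eqref{eq:translate} and the Mecke equation,
\begin{equation}\label{eq:path}
 Q(z^-)\,|\mu^+g-\mu^-g|
 \le\int z^-(x)\,\E_{z^-}\Bigl[W(\eta+x)
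 \bigl(|D_xg(S_{s(x)}\eta)|+|D_{Tx}g(S_{s(x)}\eta)|\bigr)\Bigr]\dd x.
\end{equation}

\paragraph{Weights along the path.}
Fix $x$ and put $\xi=S_{s(x)}\eta$. Each of $\xi+x$ and $\xi+Tx$ is obtained
from $\eta+x$ by raising a set of particles that all lie above the remaining
ones. By \ref{L1}, a pair keeps its weight if both or neither of its members
are raised. If only the higher member is raised, its weight does not decrease.
Therefore
\[
 W(\eta+x)\le\min\{W(\xi+x),\,W(\xi+Tx)\}.
\]
We also have $z^-(x)\le z(x)$ and $z^-(x)=z^+(Tx)\le z(Tx)$.

\paragraph{Congestion.}
Let $F(x)=\E_z[W(\eta+x)\,|D_xg(\eta)|]$. Apply the preceding inequalities in
\eqref{eq:path}, and then use Lemma~\ref{lem:gapcost} with $t=s(x)$ for each
fixed $x$. Since $T$ preserves $\mathrm dx$,
\[
 Q(z^-)\,|\mu^+g-\mu^-g|
 \le e^\Lambda\int\bigl(z(x)F(x)+z(Tx)F(Tx)\bigr)\dd x
 =2e^\Lambda\int z(x)F(x)\dd x.
\]
A second use of the Mecke equation gives
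\[
 \int z(x)F(x)\dd x
 =Q(z)\,\E_\mu\sum_{x\in\eta\cap\cR}|g(\eta)-g(\eta-x)|
 \le Q(z)\sqrt{m\,\cE(g)},
\]
where the inequality follows from Cauchy--Schwarz and \eqref{eq:moments}.
Finally, $Q(z)\le Q(z^-)$ by Lemma~\ref{lem:remove}.
\end{proof}

\section{Glauber mixing}\label{sec:mixing}

\subsection{Restoring one layer at a time}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
The function $P_\tau g$ is increasing by Lemma~\ref{lem:monotone}(i).
Since $z^-\preceq z$, part (ii) of that lemma gives
$\mu^-P_\tau g\le\mu P_\tau g=\mu g$. Hence
\[
 \mu^+P_\tau g-\mu g
 \le\mu^+P_\tau g-\mu^-P_\tau g
 \le2e^\Lambda\sqrt{m\,\cE(P_\tau g)}
\]
by Lemma~\ref{lem:flow}. Now apply \eqref{eq:smoothing}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pure}]
For $0\le k\le N$, define
\begin{equation}\label{eq:zk}
 z_k=\begin{cases}z&\text{for species }\sA,\\
                  z\circ T^{-k}&\text{for species }\sB.\end{cases}
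\end{equation}
Then $z_k\le z$ and $z\preceq z_k$. Each $(w,z_k)$ is a layered gas, for which
the same values of $N$, $\Lambda$, and $m$ may be used. Write $\mu_k$ and
$P_t^{(k)}$ for its Gibbs measure and semigroup. By \eqref{eq:zpm},
$\mu_k^+=\mu_{k+1}$. In $\cR$ we have $\mu_0=\mu$ and, by \ref{L3},
$\mu_N=\pi_\sA$.

Put $\tau=t_*/N=64N^2m^3e^{2\Lambda}$, and define
\[
 g_0=M,\qquad g_{k+1}=P^{(k)}_\tau g_k\quad(0\le k<N).
\]
Each $g_k$ is increasing. It is the expectation of $M$ after a run with
changing activities, so \eqref{eq:count} gives $|g_k(\eta)|\le|\eta|+m$.
Thus $\Var_{\mu_k}g_k\le5m^2$ by \eqref{eq:moments}.
Lemma~\ref{lem:layer}, applied to $(w,z_k)$, now yields
\[
 \mu_{k+1}g_{k+1}-\mu_kg_k
 \le2e^\Lambda\sqrt{\frac{5m^3}{2e\tau}}
 \le2e^\Lambda\sqrt{\frac{m^3}{\tau}}=\frac1{4N}.
\]
Summing over $k$ gives $\pi_\sA g_N\le\mu M+1/4$.

It remains to compare $g_N$ with the original dynamics. Since $z\preceq z_k$,
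Lemma~\ref{lem:monotone}(i) gives $P_\tau g\le P^{(k)}_\tau g$ for every
increasing $g$. By induction,
\[
 P_{(k+1)\tau}M=P_\tau(P_{k\tau}M)\le P_\tau g_k\le g_{k+1}.
\]
Hence $P_{t_*}M\le g_N$, which proves the first inequality.

For the second, exchange the species and reflect heights by $s\mapsto N-s$.
This preserves \ref{L2}, \ref{L3}, $\Lambda$, and $m$. It preserves \ref{L1}
because $w(T^{-1}x,x')=w(x,Tx')$. It exchanges $\pi_\sA$ with $\pi_\sB$ and
replaces $M$ by $-M$.
\end{proof}

\subsection{Arbitrary initial states}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
Run two chains from $\eta$ and $\eta'$ with the same proposals, as in
Section~\ref{sec:coupling}. The pair is a Markov process, and the chains stay
equal once they meet. Divide time into rounds of length $2t_*$.

\paragraph{One round.}
At time zero, draw an independent auxiliary configuration from $\Pi_z$ in
$\cR$, with its own lifetimes. Let $\Xi$ consist of the auxiliary particles
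and the proposals that are alive at time $t_*$, whether or not they were
accepted. Then $\Xi\sim\Pi_z$, and its remaining lifetimes are independent
exponentials. At time $t_*$, start an upper chain from the $\sA$ particles of
$\Xi$ and a lower chain from its $\sB$ particles. These two chains remain
ordered, and their initial laws are $\pi_\sA$ and $\pi_\sB$.
By Lemma~\ref{lem:pure}, they differ at time $2t_*$ with probability at most
\[
 \pi_\sA P_{t_*}M-\pi_\sB P_{t_*}M\le\tfrac12.
\]
Suppose all particles of $\eta$ and $\eta'$ have died by time $t_*$. Both
original chains are then subsets of $\Xi$, so they lie between the lower and
upper chains from that time on. Consequently, they differ at the end of the
round with probability at most
\begin{equation}\label{eq:round}
 \tfrac12+e^{-t_*}(|\eta|+|\eta'|).
\end{equation}

\paragraph{Iteration.}
Let $\eta_j,\eta'_j$ be the states after $j$ rounds, and put
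\[
 q_j=\Pr(\eta_j\ne\eta_j'),\qquad
 n_j=\E\bigl[(|\eta_j|+|\eta_j'|)\mathbf 1_{\{\eta_j\ne\eta_j'\}}\bigr].
\]
By the Markov property, \eqref{eq:round}, and \eqref{eq:count},
\[
 q_{j+1}\le\tfrac12q_j+e^{-t_*}n_j,\qquad
 n_{j+1}\le2mq_j+e^{-t_*}n_j.
\]
Since $t_*\ge64m$, we have $(8m+1)e^{-t_*}\le3/4$. It follows that
\[
 q_{j+1}+\frac{n_{j+1}}{8m}\le\frac34\Bigl(q_j+\frac{n_j}{8m}\Bigr).
\]
Take $\eta'\sim\mu$. Then $q_0+n_0/(8m)\le(9+|\eta|)/8$.
Using $\log(4/3)>2/7$, we obtain
\[
 \TV(P_t(\eta,\cdot),\mu)
 \le\frac{9+|\eta|}{8}\Bigl(\frac34\Bigr)^{\lfloor t/(2t_*)\rfloor}
 \le(2+|\eta|)e^{-t/(7t_*)}.
\]
This is the stated bound, because $\gamma=1/(7t_*)$.

\paragraph{The spectral gap.}
For bounded $g$, the last bound and \eqref{eq:moments} give
$\Var_\mu(P_tg)\le C_ge^{-2\gamma t}$ for all $t$, with $C_g<\infty$.
The spectral measure of $g-\mu g$ therefore gives no mass to $[0,\gamma)$.
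Bounded functions are dense in $L^2(\mu)$, so the gap is at least $\gamma$.
\end{proof}

\section{Approximate counting and infinite volume}\label{sec:counting}

\subsection{The finite-volume algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:algorithms}]
To sample, run the dynamics from the empty configuration for time
$t=3400m^6\log(2/\eps)$. Theorem~\ref{thm:mixing} gives the accuracy, and the
expected number of updates is at most $2mt$.

To count, use the standard product of ratios~\cite{JVV86} along the activities
$z_k$ in \eqref{eq:zk}, with $N=m$ and $\Lambda\le1$. Let $Z_k$ be the
partition function of $z_k$ restricted to $\cR$. Then $Z_0=Z$ and
$Z_N=\exp\{z_\sA\operatorname{vol}(\cR_\sA)\}$. The activity $z_{k+1}$ is
obtained from $z_k$ by forbidding species $\sB$ in one slab. Thus
\[
 p_k:=\frac{Z_{k+1}}{Z_k}
 =\mu_k(\text{that slab contains no $\sB$ particle of $\cR$})\ge e^{-1},
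\]
where the inequality is Lemma~\ref{lem:remove}.

Estimate each $p_k$ by its frequency $\widehat p_k$ in
$R=\lceil200m\eps^{-2}\rceil$ independent samples. Return
$Z_N/\prod_k\widehat p_k$, or return $1$ if the product is zero.
With exact samples, the product is unbiased and has relative variance at most
\[
 (1+2/R)^m-1\le e^{\eps^2/100}-1\le\eps^2/50.
\]
By Chebyshev's inequality, its relative error is at most $\eps/2$ except with
probability $2/25$. In that case the output has relative error at most $\eps$.

Theorem~\ref{thm:layered} gives the same mixing bound for every $\mu_k$ as for
$\mu$. Draw each of the $mR$ samples with total variation error $1/(20mR)$.
This adds at most $1/20$ to the failure probability. The expected number of
updates is $O(mR\cdot m^7\log(mR))=O(m^9\eps^{-2}\log(m/\eps))$.
\end{proof}

\subsection{Pressure and infinite-volume Gibbs measures}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
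Put $\bar z=z_\sA+z_\sB$ and take $\cR=[0,L]^d$.

\paragraph{The pressure.}
Dividing a cube into $k^d$ smaller cubes and discarding the interactions
between them gives $Z^{\mathrm{free}}_{kL}\le(Z_L^{\mathrm{free}})^{k^d}$.
Separating the smaller cubes by empty corridors of width one gives
$Z^{\mathrm{free}}_{k(L+1)}\ge(Z_L^{\mathrm{free}})^{k^d}$.
Letting $k\to\infty$, we obtain
\[
 (L+1)^{-d}\log Z_L^{\mathrm{free}}\le p\le L^{-d}\log Z_L^{\mathrm{free}}.
\]
Since $0\le\log Z_L^{\mathrm{free}}\le\bar zL^d$, the two bounds differ by at
most $d\bar z/L$. Opposite boundary conditions remove total activity
$\bar zL^{d-1}$, so Lemma~\ref{lem:remove} gives
\[
 |L^{-d}\log Z-p|\le(d+1)\bar z/L.
\]
Choose $L=2+2(d+1)\bar z/\eps$, estimate $Z$ within relative error $\eps/4$ by
Theorem~\ref{thm:algorithms}, and return $L^{-d}$ times the logarithm of the
estimate. This proves (i).

\paragraph{Dependence on the boundary.}
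Use activities $(z_\sA e^\theta,z_\sB e^{-\theta})$, whose sum is at most
$e\bar z$. The \emph{shell} is the set of points of $\cR$ within distance one
of its boundary. Let $z^\uparrow$ forbid species $\sB$ in the shell, and let
$z^\downarrow$ forbid species $\sA$ there. Both have the full activities
otherwise in $\cR$, and vanish outside it. Put
\[
 D(\theta)=\mu_{z^\uparrow}M-\mu_{z^\downarrow}M
 =\frac{\mathrm d}{\mathrm d\theta}\log\frac{Z(z^\uparrow)}{Z(z^\downarrow)}.
\]
By Lemma~\ref{lem:monotone}(ii), $D(\theta)\ge0$. The shell has volume at most
$2dL^{d-1}$. Comparing both partition functions with the free one by
Lemma~\ref{lem:remove} shows that the logarithm above has absolute value at
most $2ed\bar zL^{d-1}$. Hence
$\int_0^\eps D(\theta)\dd\theta\le4ed\bar zL^{d-1}$.
By Markov's inequality, all but an $\eps$ fraction of $\theta\in[0,\eps]$
satisfy
\begin{equation}\label{eq:goodtheta}
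 D(\theta)\le4ed\bar zL^{d-1}\eps^{-2}.
\end{equation}

Let $\nu$ be an infinite-volume Gibbs measure. By definition, given the
particles outside $\cR$, its law in $\cR$ is $\mu_{z'}$. Here $z'(x)$ is the
full activity multiplied by the weights between $x$ and the outside particles.
Only activities in the shell are affected, so
$z^\downarrow\preceq z'\preceq z^\uparrow$. The same ordering holds for
opposite boundary conditions. Lemma~\ref{lem:monotone}(ii) therefore couples
$\mu$ and $\nu$ so that the expected number of differing particles in $\cR$ is
at most $D(\theta)$.

\paragraph{The sampler.}
Take $L=2\ell+8ed\bar z(2\ell)^d\eps^{-3}$, and sample $\mu$ within total
variation distance $\eps/2$. Choose $v$ uniformly in $[0,L-\ell]^d$, and
output the particles in $v+[0,\ell]^d$, translated by $-v$.
If $\nu$ is translation invariant, the same operation applied to $\nu$ gives
exactly its restriction to $[0,\ell]^d$. Any fixed point lies in the random
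window with probability at most $(2\ell/L)^d$. Under \eqref{eq:goodtheta}, the
total error is therefore at most
$\eps/2+D(\theta)(2\ell/L)^d\le\eps$. This proves (ii).
\end{proof}

\section{Spatially coupled graphs}\label{sec:graphs}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We realize the hard-core model as the set of occupied cells of a layered gas.

\paragraph{The gas.}
Take $Y_\sA=U$ and $Y_\sB=V$ with counting measure. A particle $(y,s)$ lies in
the cell $(y,\lceil s\rceil)$. Put $\zeta=\log(1+\lambda)$. Give species $\sA$
activity $\zeta$ at heights $s\le N-r$, give species $\sB$ activity $\zeta$ at
heights $s>r$, and set the remaining activities to zero. Two particles in cells
$(u,i)$ and $(v,j)$ have weight zero if $uv\in E$ and $|i-j|\le r$, and weight
one otherwise.

Raising the higher of two particles increases $|i-j|$ by one, so \ref{L1}
holds. Condition \ref{L2} is immediate. An $\sA$ particle below height zero
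has $i\le0$, while every admissible $\sB$ particle has $j\ge r+1$.
The same argument at the top gives \ref{L3}. The layer activity is
$b\zeta=\Lambda$, and we may take $m=N(1+\Lambda)$.

The cells in $\cR$ with positive activity are the vertices of $H^{r,N}$. Under
the Poisson law, each is occupied independently with odds
$e^\zeta-1=\lambda$. Hence, under $\mu$, the set $I$ of occupied cells has the
hard-core distribution. Given $I$, an occupied cell contains exactly one
particle with probability $\zeta/\lambda$.

\paragraph{The upper bound.}
For a function $f$ of $I$, put $J(f)=\E\sum_{v\in I}(f(I)-f(I-v))^2$.
A death changes $I$ only if the particle was alone in its cell, so
$\cE(f)=(\zeta/\lambda)J(f)$. The Dirichlet form of single-site Glauber
dynamics is $J(f)/(n(1+\lambda))$. Moreover,
$(1+\lambda)\zeta/\lambda\le1+\zeta\le1+\Lambda$.
Theorem~\ref{thm:layered} therefore gives
\[
 t_{\mathrm{rel}}\le\frac{n(1+\Lambda)}{\gamma}
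 \le448\,nN^6(1+\Lambda)^4e^{2\Lambda}\le Cn^7e^{3\Lambda},
\]
where we used $N\le2(N-r)\le n$. The mixing bound follows from
$\mu_{\min}\ge(\min\{1,\lambda\}/(1+\lambda))^n$.

\paragraph{The lower bound.}
Take $H=K_{k,k}$, $r=0$, and $\lambda=1$, so that $e^{\Lambda/2}=2^k$.
The coupled graph consists of disjoint copies of $H$, each with
$Z_H=2^{k+1}-1$ independent sets. Let $f$ indicate that the left side of the
first copy contains an occupied vertex. Its variance is at least
$(2^k-1)/(2Z_H)$, and its Glauber Dirichlet form is $k/(2nZ_H)$. Thus
$t_{\mathrm{rel}}\ge(2^k-1)n/k\ge2^k$. The same calculation proves the claim
about $K_{N,N}$ in Remark~\ref{rem:scope}.
\end{proof}

\section{Further questions}

\paragraph{The optimal exponent.}
We have not optimized the exponent six in Theorem~\ref{thm:mixing}.
When two phases coexist, diffusion of the interface suggests a relaxation time
of order $L^{d+1}$ in a cube at fixed activity. Is that the worst case over
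the phase diagram?

\paragraph{Other boundary conditions.}
With free or periodic boundary conditions, coexistence should make Glauber
dynamics slow. Is there nevertheless a polynomial-time approximation scheme
for these finite-volume partition functions at all activities?
Corollary~\ref{cor:infinite} determines only their leading exponential order.

\paragraph{Nearest-neighbor lattices.}
On $\Z^d$, an interface parallel to a coordinate plane can be pinned by the
lattice~\cite{Dob72}, so the direct analogue of Theorem~\ref{thm:mixing}
should not be expected. A tilted interface contains steps that can move
locally. Does the hard-core model on $\Z^d$ mix in polynomial time at all
fugacities under suitably tilted opposite boundary conditions?

\end{document}
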